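\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcounter{intro}
\newtheorem{theo}[intro]{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\eps}{\varepsilon}

\title[Poincar\'e--Einstein metrics on the ball]{Non-uniqueness of
Poincar\'e--Einstein metrics on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

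\begin{document}

\begin{abstract}
A Poincar\'e--Einstein metric on the ball need not be determined by its
conformal infinity. For all $n\ge3$ and all $N$, we find an open set of
conformal classes on $\esf^n$, each of which bounds $N$ pairwise non-isometric
Einstein metrics on the $(n+1)$-ball. When $n\ge5$, these classes can be taken
to have positive scalar curvature. The main tool is a bridge principle at
infinity that acts on all nondegenerate fillings of a conformal manifold at once.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Einstein metrics have their own asymptotic Plateau problem. One is given a
compact $(n+1)$-manifold $X$ and a conformal class $[\gamma]$ on $\partial X$.
One looks for a metric $g$ on the interior with $\Ric=-ng$ such that, for a
boundary defining function $x$, the metric $x^2g$ extends to $X$ and induces
$[\gamma]$ on $\partial X$. Such a $g$ is called {\em Poincar\'e--Einstein},
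and $[\gamma]$ is its {\em conformal infinity}.

Graham and Lee \cite{GL} solved this problem on the ball $\B^{n+1}$ for classes
near the round one. Biquard \cite{Bi} and Lee \cite{Lee} extended their theorem
to perturbations of any nondegenerate solution. The hope that the solution is
determined by its boundary data is discussed in the introductions of \cite{Lee}
and \cite{MP}, and on the ball there is evidence for it. The round sphere bounds
only hyperbolic space \cite{Q,DJ,LQS}. G.~Li \cite{Li} proved uniqueness for
certain homogeneous classes. Chang, Ge and Qing \cite{CGQ}, and the same authors
with Jin \cite{CGJQ}, proved it for all classes near the round one.

On other manifolds uniqueness fails. The black holes of Hawking and Page
\cite{HP} give two solutions on $D^2\times\esf^{n-1}$. Anderson \cite{An} and
Craig \cite{Cr} obtained infinite families by Dehn filling. Aharony, Urbach and
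Weiss \cite{AUW} found many solutions bounded by a product of two spheres, by a
mechanism that goes back to B\"ohm \cite{Bo1}. All these examples have
nontrivial topology. To our knowledge, the following has remained open in every
dimension $n+1\ge4$:

\begin{question}
Is a Poincar\'e--Einstein metric on $\B^{n+1}$ determined, up to isometry, by
its conformal infinity? Is this so at least when the conformal infinity has
positive scalar curvature?
\end{question}

We answer the first part for all $n\ge3$.

\begin{theo}\label{A}
Let $n\ge3$ and $N\ge1$. There is a nonempty $C^\infty$-open set of metrics
$\gamma$ on $\esf^n$ such that $[\gamma]$ is the conformal infinity of $N$
pairwise non-isometric, nondegenerate Poincar\'e--Einstein metrics on $\B^{n+1}$.
\end{theo}

The method comes from the work of Mart\'in and White \cite{MW} on
area-minimizing surfaces in $\h^3$. They change the topology of a surface by
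attaching a very thin bridge at infinity. They list the possible blow-ups, and
show with positive barriers that none has a bounded Jacobi field. The new
surface inherits this property, so the operation can be repeated. For Einstein
metrics the same scheme gives the following (see Theorem~\ref{th:bridge}).

\begin{theo}[Bridge principle at infinity]\label{B}
Let $X'$ be obtained from $X$ by attaching a handle of index $k$, where
$1\le k\le n-1$, and let $\gamma$ be a metric on $\partial X$. There are metrics
$\gamma_i$ on $\partial X'$, {\bf depending only on $\gamma$ and the attaching
map}, with this property: every nondegenerate Poincar\'e--Einstein metric on $X$
with conformal infinity $[\gamma]$ gives rise, for large $i$, to one on $X'$
with conformal infinity $[\gamma_i]$.
\end{theo}

The case $k=1$ is the boundary connected sum of Mazzeo and Pacard \cite{MP}, who
also asked about other surgeries. For $k\ge2$ the boundary necks we use are
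modeled on products of a sphere and a hyperbolic space, as in the work of
Ammann, Dahl and Humbert \cite{ADH} on the Yamabe invariant.

For $n\ge4$ we start with many solutions on a manifold that is not a ball, and
we cancel its topology with handles. This also answers the second part of the
question when $n\ge5$.

\begin{theo}\label{C}
If $n\ge5$, the metrics $\gamma$ in Theorem~\ref{A} can be chosen to have
positive scalar curvature.
\end{theo}

The four-ball needs a different source of non-uniqueness. We use a metric on
$\esf^3$ containing a long region $T^2\times[0,L]$, and we contract either one
of the two circles in the interior. The competition between two such fillings of
a flat torus is familiar in physics \cite{SSW}. Our point is that both fillings
can be closed up to balls with the same boundary. We do not obtain positive
scalar curvature for $n=3$ or $n=4$, and in those dimensions the second part of
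the question remains open.

\section{Preliminaries}

Throughout, $n\ge3$ and $\delta=3/2$. We fix a smooth nonincreasing function
$\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We write
$E(g)=\Ric(g)+ng$, and we call $g$ Einstein if $E(g)=0$.

\subsection{Conformally compact metrics}
Let $X$ be a compact $(n+1)$-manifold with boundary, not necessarily connected,
and let $x$ be a smooth defining function. A tensor is $O_\infty(x^s)$ if it and
each of its covariant derivatives have $g$-norm $O(x^s)$.

If $g=z^{-2}\bar g$ with $\bar g=dz^2+\gamma_z$ smooth on a collar of
$\partial X$, then
\begin{equation}\label{eq:E}
E(g)=\Ric(\bar g)+(n-1)z^{-1}\bar\nabla^2z+z^{-1}(\bar\Delta z)\,\bar g .
\end{equation}
Thus $|E|_g=O(z^2)$ exactly when $\partial_z\gamma_z=0$ at $z=0$. Moreover
$E=O_\infty(z^3)$ if $\gamma_z=\gamma-z^2S_\gamma$, where $S_\gamma$ is the
Schouten tensor.

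We call $g$ {\bf admissible} if, near $\partial X$, it differs by
$O_\infty(x^2)$ from a metric $g_0$ such that $x^2g_0$ is smooth on $X$ and
$|E(g_0)|=O(x^2)$. By the normal form of \cite{GL}, applied to $g_0$, every
$\gamma$ in the conformal infinity then determines a collar in which
\begin{equation}\label{eq:collar}
g=z^{-2}(dz^2+\gamma)+O_\infty(z^2).
\end{equation}
Conversely, \eqref{eq:collar} gives $E(g)=O_\infty(z^2)$, with constants
depending only on local bounds for $\gamma$ and for the remainder. In this paper
a {\bf Poincar\'e--Einstein metric} is an admissible Einstein metric with
$x^2g\in C^{2,1/2}(X)$.

Let $P=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric
$2$-tensors. For Einstein metrics $P=\nabla^*\nabla-2\Rc$, with the convention
$\Rc g=\Ric$. A Poincar\'e--Einstein metric is {\bf nondegenerate} if $P$ has
trivial $L^2$ kernel. We use the following result.

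\begin{theorem}[Lee {\cite[Theorem C and Proposition D]{Lee}}]\label{th:lee}
Suppose $\bar g=x^2g$ is a $C^{2,1/2}$ metric on $X$ with $|dx|_{\bar g}=1$ on
$\partial X$. For $0<s<n$, the operator $P:x^sC^{2,1/2}\to x^sC^{0,1/2}$ is
Fredholm of index zero, and its kernel is the $L^2$ kernel of $P$. (The H\"older
spaces are those of $g$.)
\end{theorem}

\subsection{Warped Einstein metrics}
Let $m\ge1$, $k\ge2$ and $l\ge0$ with $m+k+l=n$. Let $g_\kappa$ be a
$k$-dimensional metric of constant curvature $\kappa$, and $g_{\rm flat}$ an
$l$-dimensional flat metric. Consider
\begin{equation}\label{eq:warp}
dr^2+a_1(r)^2g_{\esf^m}+a_2(r)^2g_\kappa+a_3(r)^2g_{\rm flat},
\end{equation}
where $a_1$ is odd, $a_2$ and $a_3$ are even, and $a_1'(0)=a_2(0)=a_3(0)=1$.
Metrics of this kind were studied by B\"ohm \cite{Bo2}. Put
$(d_1,d_2,d_3)=(m,k,l)$ and
\[
p_j=\frac{a_j'}{a_j},\quad \Theta=\sum d_jp_j,\quad V=\prod a_j^{d_j},\quad
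y_1=\frac{m-1}{a_1^2},\quad y_2=\frac{(k-1)\kappa}{a_2^2},\quad y_3=0.
\]
The equation $\Ric=-\Lambda g$ becomes
\begin{equation}\label{eq:ode}
p_j'+\Theta p_j=\Lambda+y_j,\qquad \Theta'=\Lambda-\sum d_jp_j^2 .
\end{equation}

\begin{proposition}\label{pr:ode}
Near $r=0$ there is a unique analytic solution, and it is analytic in
$(\kappa,\Lambda)$. If $\Lambda=n$ and $\kappa\ge-1$, it exists for all $r$, the
$a_j$ are increasing, and with $z=2e^{-r}$ we have
\begin{equation}\label{eq:exp}
za_j=A_j(\kappa)+\tilde A_j(\kappa)z^2+O(z^3),\qquad A_j(\kappa)>0 .
\end{equation}
The solution extends holomorphically to complex $\kappa$ near any such value.
There \eqref{eq:exp} holds uniformly, and may be differentiated with respect to
$r$ any number of times.
\end{proposition}

\begin{proof}
Use the equations for $j=2,3$ and the equation for $\Theta'$. In terms of
$Y=(a_1/r,\,a_1',\,a_2,\,a_3,\,a_2'/r,\,a_3'/r)$ they read $rY'=F(r^2,Y)$, with
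$F$ analytic. The initial value is the zero of $F(0,\cdot)$ whose first four
entries are $1$. There $D_YF$ has eigenvalues $-1,0,0,0,-m-1,-m-1$. None is
positive, so the Briot--Bouquet theorem gives a unique solution that is analytic
in $r^2$ and in the parameters. For this metric, $\Ric+\Lambda g$ is a function
$e(r)$ times $a_1^2g_{\esf^m}$. The Bianchi identity says that $a_1^2e$ is
constant, so $e=0$.

Let $\Lambda=n$ and $\kappa\ge-1$. As long as $a_2\ge1$, we have
$(Vp_j)'=V(n+y_j)\ge V$. So all the $p_j$ stay positive, and the $y_j$ are
bounded away from $r=0$. Since $p_j'\le n+y_j$, the solution is global.

From $\Theta'\le n-\Theta^2/n$ we get $\Theta\le n\coth r$. The equation for
$p_j$ then gives $\liminf p_j>0$, hence $y_j\to0$, hence $\liminf p_j\ge1$. As
$\sum d_jp_j\le n\coth r$, it follows that $p_j\to1$. (If $l=0$, then $p_3\to1$
follows from its equation.)

Together with $y_j'=-2p_jy_j$, the equations for the $p_j$ form an autonomous
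polynomial system for $U=(p_j-1,y_j)$. Its linearization at $U=0$ is
diagonalizable, with eigenvalues $-2$, $-n$ and $-2n$. So all small complex
solutions satisfy $U=e^{-2r}U_0+O(e^{-3r})$, uniformly and with derivatives, and
they depend holomorphically on their initial values. Integrating $p_j-1$ gives
the remaining assertions.
\end{proof}

\section{$L^\infty$ nondegeneracy}

Bounded solutions of $Ph=0$ are plentiful, since the conformal infinity can be
varied. So the strict $L^\infty$ stability of \cite{MW} has to be replaced by a
weighted notion.

\begin{definition}
Let $(M,g)$ be a complete Einstein manifold and $w$ a positive continuous
function. We say that $(M,g,w)$ is {\bf $L^\infty$ nondegenerate} if $h=0$ is
the only solution of $Ph=0$ with $|h|/w$ bounded.
\end{definition}

By Theorem~\ref{th:lee} and interior estimates, a nondegenerate
Poincar\'e--Einstein metric is $L^\infty$ nondegenerate for $w=x^\delta$. In
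other cases we will use the following identity. If $Ph=0$ and $F=|h|$, then
wherever $F>0$,
\begin{equation}\label{eq:kato}
F\Delta F+2\langle\Rc h,h\rangle=F^2\,|\nabla(h/F)|^2 .
\end{equation}

\begin{lemma}\label{le:hyp}
Let $k,m\ge1$ with $k+m=n$. Write the upper half-space $\h^{n+1}$ as
$\{(s,y,z)\}=\R^{k-1}\times\R^{m+1}\times(0,\infty)$. Put
$\rho=(|y|^2+z^2)^{1/2}$ and $\nu=\delta+1/n$. Then $\h^{n+1}$ is $L^\infty$
nondegenerate for the weight $W=z^\delta(1+\rho^{-\nu})$, and hence for every
weight $w\le CW$.
\end{lemma}

\begin{proof}
We have $\Delta z^\delta=\delta(\delta-n)z^\delta$ and
$\delta(\delta-n)\le-9/4$. Also
\[
\frac{\Delta(z^\delta\rho^{-\nu})}{z^\delta\rho^{-\nu}}
=\delta(\delta-n)+\frac{z^2}{\rho^2}\,\nu(\nu+k-1-2\delta).
\]
This is affine in $z^2/\rho^2\in[0,1]$. At $z=\rho$ it equals
$-\delta(m+1)+\frac1n(k-1+\frac1n)<-2$. Thus $\Delta W+2W\le-cW$ for some $c>0$,
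and $|\nabla\log W|$ is bounded. Let $d$ be the distance to a point. For small
$\eps>0$, the function $W_\eps=W\cosh^\eps d$ still satisfies
$\Delta W_\eps+2W_\eps<0$.

If $Ph=0$ and $0\not\equiv F\le CW$, then $F/W_\eps$ attains a positive maximum.
But $\langle\Rc h,h\rangle=|h|^2-(\tr h)^2$, so $\Delta F+2F\ge0$ there by
\eqref{eq:kato}. This is a contradiction.
\end{proof}

Some of our manifolds are collapsed, so we take limits in the following sense.
A sequence $(X_i,g_i,w_i,p_i)$ {\bf converges} to a complete $(M,g,w)$ if there
are local diffeomorphisms $\Phi_i$, from open sets exhausting $M$ into $X_i$,
such that:
\begin{itemize}
\item $p_i=\Phi_i(q_i)$ for a bounded sequence $q_i$;
\item $\Phi_i^*g_i\to g$ smoothly on compact sets;
\item $(w_i\circ\Phi_i)/w_i(p_i)\to w$ uniformly on compact sets.
\end{itemize}

\begin{theorem}[Perturbation Theorem]\label{th:pert}
Let $g_i$ be admissible metrics on $X_i$. Let $w_i=x_i^\delta$, where the $x_i$
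are uniformly bounded smooth defining functions. Assume that
\begin{enumerate}[\rm (a)]
\item for every choice of interior points $p_i$, every subsequence of
$(X_i,g_i,w_i,p_i)$ has a further subsequence with an $L^\infty$ nondegenerate
limit;
\item $\sup\,(|E(g_i)|+|\nabla E(g_i)|)/w_i\to0$.
\end{enumerate}
Then for large $i$ there is a nondegenerate Poincar\'e--Einstein metric on $X_i$
with the same conformal infinity as $g_i$. Its difference from $g_i$ tends to
$0$ uniformly in $C^2$.
\end{theorem}

\begin{proof}
By (a), for large $i$ the curvature of $g_i$, any fixed number of its
derivatives, and the oscillation of $\log w_i$ on unit balls are uniformly
bounded. Let $\|h\|_j$ be the supremum over $p$ of $w_i(p)^{-1}$ times the
$C^{j,1/2}$ norm of $\exp_p^*h$ on a ball of small fixed radius. For each $i$
this is a norm on $x_i^\delta C^{j,1/2}$.

\begin{claim}\label{cl:est}
If {\rm(a)} holds, then $\|h\|_2\le C\|Ph\|_0$ for large $i$, with $C$
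independent of $i$.
\end{claim}

By Schauder estimates, $\|h\|_2\le C(\|Ph\|_0+\sup|h|/w_i)$. So if the claim
fails, then along a subsequence there are $h_i$ with $\sup|h_i|/w_i=1$ and
$\|Ph_i\|_0\to0$. Pick $p_i$ with $|h_i(p_i)|\ge w_i(p_i)/2$. A subsequence of
$\Phi_i^*h_i/w_i(p_i)$ converges to a nonzero solution of $Ph=0$ with $|h|\le w$
on the limit given by (a). This contradiction proves the claim.

In a collar \eqref{eq:collar}, use the cutoff $\chi(z/\tau_i)$ to make $g_i$
equal to $z^{-2}(dz^2+\gamma-z^2S_\gamma)$ for $z\le\tau_i$. The change is
$O_\infty(z^2)$ and is supported in $z\le2\tau_i$. Since $\delta<2$, conditions
(a) and (b) persist if $\tau_i\to0$ fast enough. Now $x_i^2g_i$ is smooth and
$E(g_i)=O_\infty(x_i^3)$. By the claim and Theorem~\ref{th:lee}, $P$ has a
uniformly bounded inverse.

Consider the equation in Bianchi gauge,
\[
E(g_i+h)+\operatorname{div}^*_{g_i+h}\omega=0,\qquad
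\omega=-\operatorname{div}_{g_i}h+\tfrac12d\tr_{g_i}h,
\]
where $\operatorname{div}^*$ is the symmetrized covariant derivative. It has the
form $E(g_i)+\frac12Ph+Q(h)=0$. Since the $w_i$ are uniformly bounded, small $h$
and $h'$ satisfy
\[
\|Q(h)-Q(h')\|_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .
\]
By (b) and the contraction principle there is a solution with $\|h\|_2\to0$. It
is smooth in the interior. The metric $g_i+h$ has negative Ricci curvature, and
$|\omega|\to0$ at $\partial X_i$. In this situation the Bianchi identity and the
maximum principle give $\omega=0$; see \cite{Bi} or \cite[\S2]{MP}. So $g_i+h$
is Einstein.

For fixed $i$ we have $Ph=-2E(g_i)-2Q(h)\in x_i^3C^{0,1/2}$. By
Theorem~\ref{th:lee}, $P$ is an isomorphism for both $s=3/2$ and $s=5/2$. Hence
$h\in x_i^{5/2}C^{2,1/2}$, and $h=O_\infty(x_i^{5/2})$ by elliptic regularity.
So $g_i+h$ is admissible and $x_i^2(g_i+h)\in C^{2,1/2}(X_i)$. Finally, the
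operators $P$ of $g_i+h$ and of $g_i$ differ by $o(1)$ in operator norm. So the
former is injective on $x_i^\delta C^{2,1/2}$, and $g_i+h$ is nondegenerate.
\end{proof}

\section{Einstein tubes}

The following spaces will appear as blow-ups along a bridge. They take the place
of the minimal strips of \cite{MW}.

\begin{definition}
Let $k\ge2$, $m\ge1$, $k+m=n$ and $c\in[0,1]$. The {\bf tube} with parameter $c$
is the Einstein metric \eqref{eq:warp} on $\R^{m+1}\times\R^k$ with $l=0$ and
$\kappa=-c^2$, where $g_\kappa$ is complete. We write $a,b,p,q$ for
$a_1,a_2,p_1,p_2$, and we put $\lambda(c)=A_2/A_1=\lim b/a$.
\end{definition}

For $c=1$ we have $a=\sinh r$ and $b=\cosh r$, so the tube is $\h^{n+1}$ and
$A_1=A_2=\lambda=1$. For $m=1$ the tubes are Euclidean AdS black holes with
hyperbolic or flat horizon.

\begin{lemma}\label{le:curv}
On each tube there is a function $\mu(r)\ge1$, with $\mu\to1$ as $r\to\infty$,
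such that
\[
\langle\Rc h,h\rangle\le\mu|h|^2\quad\text{for all }h,
\qquad\quad(\Delta+2\mu)\,b^{-k}\le0 .
\]
The curvature of the tubes is bounded by a constant depending only on $n$. If
$m\ge2$, then $c\le\lambda(c)$.
\end{lemma}

\begin{proof}
Set
\[
u=1+\frac{\kappa}{b^2}-q^2\le1,\qquad \zeta=\frac{b''}b-1,\qquad
\eta=pq-\frac{b''}b .
\]
The Einstein equations give $a''/a=1-k\zeta/m$ and
\begin{equation}\label{eq:lin}
(k-1)u=(m+1)\zeta+m\eta .
\end{equation}
Differentiating the definitions, we get
\[
u'=-2q(\zeta+u),\qquad(\zeta+\eta)'=-q(\zeta+\eta+k\zeta/m)-p\eta .
\]
With \eqref{eq:lin}, these yield
\[
(b^n\zeta)'=m(p-q)\,b^n\eta,\qquad
(a^{m+1}b^{1-m}\eta)'=\frac{n(m-1)}m\,q\,a^{m+1}b^{1-m}\zeta .
\]
Now $p\ge q>0$, because $(V(p-q))'=V(y_1-y_2)\ge0$. At $r=0$ we have $\eta=0$
and $\zeta=(k-1)(1-c^2)/(m+1)$. If $c<1$, then as long as $\zeta>0$ we have
$\eta\ge0$, so $b^n\zeta$ does not decrease. If $c=1$, then $\zeta=\eta=0$. In
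all cases
\[
\zeta\ge0,\qquad\eta\ge0,\qquad0\le u\le1,
\]
and $\eta\equiv0$ if $m=1$.

The curvature operator is diagonal in a frame adapted to the splitting into
$\partial_r$, the sphere ($S$) and the base ($B$). The sectional curvatures are
$-1+W$, where
\begin{gather*}
W_{BB}=u,\qquad W_{rB}=-\zeta,\qquad W_{SB}=-\zeta-\eta,\\
W_{rS}=\frac{k\zeta}m,\qquad W_{SS}=\frac{k\zeta}m+\frac{k\eta}{m-1}\quad(m\ge2).
\end{gather*}
This gives the curvature bound.

For $j\ge2$, let $W^j$ be the diagonal curvature tensor on $\R^k\oplus\R^j$ with
sectional curvatures $j/(k-1)$ on $\R^k$, $k/(j-1)$ on $\R^j$, and $-1$ on mixed
planes. Its eigenvalues on symmetric tensors are $-j/(k-1)$, $-k/(j-1)$, $1$,
$0$ and $k+j$. By \eqref{eq:lin}, the Weyl tensor of the tube is
$\zeta W^{m+1}+\eta W^m$. Here $W^m$ is extended by zero in the direction
$\partial_r$, and it is omitted if $m=1$. So we can take
\[
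\mu=1+(n+1)\zeta+n\eta .
\]

By \eqref{eq:ode},
\[
b^k\Delta b^{-k}=-k(n+y_2)+k^2q^2=-km-k^2u+k\kappa b^{-2}\le-km-k^2u .
\]
If $m=1$, then $2\mu=2+(k+2)(k-1)u$, so $km+k^2u-2\mu=(k-2)(1-u)\ge0$. If
$m\ge2$, then \eqref{eq:lin} gives $2\mu\le2+n(k-1)u$. This is at most $km+k^2u$
at $u=0$ and at $u=1$, and hence in between.

Finally, for $m\ge2$,
\[
a^{-2}-c^2b^{-2}-(p-q)^2=W_{SS}+W_{BB}-2W_{SB}\ge0 .
\]
So $c\le b/a$, and we let $r\to\infty$.
\end{proof}

\begin{theorem}\label{th:tube}
Every tube is $L^\infty$ nondegenerate for the weight $\cosh^{-\delta}r$.
\end{theorem}

\begin{proof}
Suppose $Ph=0$ and $0\not\equiv F=|h|\le Cb^{-\delta}$. Let $L=\Delta+2\mu$,
$W_0=b^{-k}$ and $W_1=b^{-5/4}$. By \eqref{eq:kato}, $LF\ge0$ wherever $F>0$.
Since $\frac54(n-\frac54)>2$, there is an $R$ such that $LW_1<0$ for $r\ge R$.
Put
\[
s=\sup_{r\le R}\frac F{W_0},\qquad s_\eps=\sup\frac F{W_0+\eps W_1}
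\quad(\eps>0).
\]
The second quotient tends to $0$ uniformly as $r\to\infty$. The isometries of
the base act transitively. So some limit $\hat h$ of translates of $h$ satisfies
$|\hat h|\le s_\eps(W_0+\eps W_1)$, with equality at a point. By the maximum
principle that point has $r<R$, and therefore $s_\eps\le s$. Letting $\eps\to0$,
we find that $F\le sW_0$ everywhere.

Translating again, we may assume that $F=sW_0$ at some point. The function
$F-sW_0\le0$ is subharmonic wherever $F>0$, so it vanishes identically. Then
$LF\le0$. By \eqref{eq:kato}, the tensor $h/F$ is parallel and
$\langle\Rc h,h\rangle=\mu|h|^2$. The sectional curvatures are negative for
large $r$, so a parallel symmetric tensor is a multiple of $g$. But $\Rc g=-ng$,
a contradiction.
\end{proof}

Given a $k$-manifold $(B,g_B)$ and a smooth function $c:B\to[0,1]$, the {\bf
tube over $(B,c)$} is $\R^{m+1}\times B$ with the metric
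\begin{equation}\label{eq:over}
G=dr^2+a(r;c)^2g_{\esf^m}+b(r;c)^2g_B .
\end{equation}
We compactify the fibers using $z=2e^{-r}$. The conformal infinity is then
\begin{equation}\label{eq:inf}
\big[\,g_{\esf^m}+\lambda(c)^2g_B\,\big].
\end{equation}
Replacing $a$ and $b$ by $A_1\sinh r$ and $A_2\cosh r$ changes $G$ by
$O_\infty(z^2)$, and changes nothing where $c=1$. The result is smoothly
conformally compact, with $|E|=O(z^2)$. This shows that the metrics built below
from such tubes are admissible.

We call a sequence $(B_i,c_i)$ {\bf slowly varying} if the sectional curvatures
of $B_i$ are $-c_i^2+o(1)$, and all covariant derivatives of positive order of
$c_i$ and of the curvature tend to $0$, uniformly.

\begin{lemma}\label{le:slow}
The tubes over a slowly varying sequence, with the weight $\cosh^{-\delta}r$,
satisfy {\rm(a)} and {\rm(b)} of Theorem~\ref{th:pert} at points whose distance
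to $\partial B_i$ tends to infinity. The limits are tubes or
$(\h^{n+1},z^\delta)$.
\end{lemma}

\begin{proof}
Pull back by the exponential maps of the $B_i$. A subsequence of the bases
converges to a space of curvature $-c^2$, with $c_i\to c$. If $r(p_i)$ is
bounded, the limit is a tube. In particular $E\to0$ smoothly where $r$ is
bounded.

By Proposition~\ref{pr:ode}, \eqref{eq:collar} holds for $r\ge1$, with uniform
local bounds. So if $r(p_i)\to\infty$, the limit is $(\h^{n+1},z^\delta)$. Also
$|E|+|\nabla E|\le Ce^{-2r}$ uniformly, which gives (b) because $\delta<2$.
\end{proof}

\section{Bridge principle at infinity}

To tell metrics apart we use two isometry invariants,
\[
K(g)=\sup|{\rm Rm}_g|,\qquad v(g)=\inf_p\vol_g B_g(p,1).
\]
For a Poincar\'e--Einstein metric both are finite and positive. Let $K_0=K_0(n)$
be an upper bound for $K$ on all tubes.

\begin{theorem}[Bridge Theorem]\label{th:bridge}
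Let $k,m\ge1$ with $k+m=n$. Let $X'$ be obtained from $X$ by attaching a handle
along an embedding $\esf^{k-1}\times D^{m+1}\to\partial X$, and let $\gamma$ be
a metric on $\partial X$. There are metrics $\gamma_i$ on $\partial X'$ with the
following property. If $g$ is any nondegenerate Poincar\'e--Einstein metric on
$X$ with conformal infinity $[\gamma]$, then for large $i$ there is a
nondegenerate Poincar\'e--Einstein metric $g_i'$ on $X'$ with conformal infinity
$[\gamma_i]$. Furthermore:
\begin{enumerate}[\rm (1)]
\item If $K(g)\ge K_0$, then $K(g_i')\to K(g)$.
\item If $k=1$, then $v(g_i')\to v(g)$.
\item If $2\le k\le n-2$ and $\gamma$ has positive scalar curvature, then
$[\gamma_i]$ contains a metric of positive scalar curvature for large $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
After an isotopy of the attaching map, we have coordinates
$(s,y)\in\esf^{k-1}\times D^{m+1}$ in which $\gamma=\sigma+|dy|^2+O(|y|)$, where
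$\sigma$ is a metric on $\esf^{k-1}$. Write $g$ in the form \eqref{eq:collar}.
Any two collars differ near $\partial X$ by a diffeomorphism fixing
$\partial X$, so we may use one collar for all $g$. Let $x\le1$ be a defining
function that equals $z$ near $\partial X$. Near the attaching sphere put
\[
\rho=(|y|^2+z^2)^{1/2},\qquad t=-\log\rho .
\]

Let $\nu$ be as in Lemma~\ref{le:hyp}. Since $\nu>\delta$, we can choose
$T=T_i>i$ and a smooth function $\psi$ with
\[
\psi=0\ \text{ for }t\le i,\qquad\psi=\delta t\ \text{ for }t\ge T,\qquad
0\le\psi'\le\nu,\qquad\psi\le\delta t\ \text{ for }t\ge0 .
\]

We build an approximate solution $g_i$ in three steps. First, multiply the
remainder in \eqref{eq:collar} by $1-\chi(e^iz)$. The metric is now
$z^{-2}(dz^2+\gamma)$ for $z\le e^{-i}$.

Second, for $t\ge T$ replace $\gamma$ by
\[
\chi(t-T+1)\,\gamma+\big(1-\chi(t-T+1)\big)(\sigma+|dy|^2).
\]
Define $r$ by $\cosh r=\rho/z$. For $t\ge T+1$ the metric has become
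\[
z^{-2}(dz^2+|dy|^2+\sigma)
=dr^2+\sinh^2r\,g_{\esf^m}+\cosh^2r\,(dt^2+e^{2t}\sigma).
\]
This has the form \eqref{eq:over} with $c=1$.

Third, replace the region $t\ge T+1$ by the tube over a $k$-disk $B$, defined as
follows.
\begin{itemize}
\item If $k\ge2$, let $c(t)=\chi(t/T-1)$. Let $f$ satisfy $f'=cf$, with $f=e^t$
for $t\le2T$. On $[T+1,4T]\times\esf^{k-1}$ put $g_B=dt^2+f^2\sigma$. Fix a
metric on $D^k$ that is a product with $\sigma$ near the boundary. Multiply it
by $f(4T)^2$, and use it to cap off the end $t=4T$, with $c=0$ on the cap. These
bases are slowly varying.
\item If $k=1$, let $B$ consist of the two intervals $[T+1,2T]$ joined at
$t=2T$, and put $a=\sinh r$ and $b=\cosh r$. This piece is hyperbolic.
\end{itemize}

The resulting manifold is $X'$, and $g_i$ is admissible. Its conformal infinity
$[\gamma_i]$ does not depend on $g$. As weight we take $w_i=x^\delta e^{\psi}$
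on the old part and $w_i=\cosh^{-\delta}r$ on the tube. These agree for
$t\ge T$. Note that $w_i\le1$, and that $w_i^{1/\delta}$ is a smooth defining
function.

\begin{claim}\label{cl:limits}
The sequence $(X',g_i,w_i)$ satisfies {\rm(a)} and {\rm(b)} of
Theorem~\ref{th:pert}. Each limit is a component of $(X,g)$, a tube, or
$\h^{n+1}$.
\end{claim}

If $p_i$ stays in a compact subset of the interior of $X$, the limit is a
component of $(X,g,x^\delta)$. If $k\ge2$ and $p_i$ lies over the cap or has
$t\ge3T/2$, then Lemma~\ref{le:slow} applies. If $k=1$ and $t(p_i)\ge3T/2$, the
limit is hyperbolic. Its weight is $z^\delta$ or $(z/\rho)^\delta$, and
Lemma~\ref{le:hyp} covers both.

In the remaining case $z(p_i)\to0$. Dilating the collar coordinates by
$1/z(p_i)$, we obtain $\h^{n+1}$ in the limit. If $\rho(p_i)/z(p_i)\to\infty$,
or if $p_i$ stays away from the attaching sphere, the limit weight is
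$z^\delta$. Otherwise, since $0\le\psi'\le\nu$, it is at most
$Cz^\delta(1+\rho^{-\nu})$. So Lemma~\ref{le:hyp} applies, and (a) holds.

We turn to (b). Away from the part of the tube with $t\ge2T$ (cap included) and
from the zone $T\le t\le T+1$, the metric has the form \eqref{eq:collar} with
uniform bounds. There $E=0$ for $z\ge2e^{-i}$, while
\[
|E|+|\nabla E|\le Cz^2\le Ce^{-i/2}w_i\qquad\text{for }z\le2e^{-i}.
\]
In the zone $T\le t\le T+1$, dilate the coordinates by $e^T$. The compactified
metrics are even in $z$, and they converge smoothly, up to $z=0$, to a Euclidean
metric. By \eqref{eq:E}, $|E|+|\nabla E|=o(1)(z/\rho)^2=o(w_i)$. On the rest of
the tube, we use Lemma~\ref{le:slow} if $k\ge2$, and $E=0$ if $k=1$. This proves
the claim.

Theorem~\ref{th:pert} now gives $g_i'$. Assertion (1) follows from the list of
limits. If $k=1$, only $(X,g)$ and $\h^{n+1}$ occur, and the maps $\Phi_i$ can
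be taken injective. This gives (2), since $v(g)\le v(\h^{n+1})$.

It remains to prove (3), so let $m\ge2$. Let $\mathcal L=-\alpha\Delta+{\rm
scal}$ be the conformal Laplacian, where $\alpha=4(n-1)/(n-2)$. It suffices to
find a positive function $\phi$ on $\partial X'$ with $\mathcal L\phi>0$. On the
boundary $\rho=|y|$, and
\[
\Delta_\gamma\rho^{-1/2}=\big(\tfrac34-\tfrac m2+O(\rho)\big)\rho^{-5/2}<0
\qquad\text{for small }\rho .
\]
Fix a small $\rho_0$, and then a small $\eps>0$. The function
$1+\eps\chi(\rho/\rho_0)\rho^{-1/2}$ is then a strict supersolution of
$\mathcal L_\gamma$ off the attaching sphere. We use it for $t\le T$.

For $t\ge T$, represent $[\gamma_i]$ by $\rho^{-2}$ times the modified metric
$\gamma$, continued over $B$ by the metric in \eqref{eq:inf}. In this conformal
gauge our function becomes
\[
e^{-(n-2)t/2}+\eps e^{-\theta t},\qquad\theta=(n-3)/2 .
\]
Multiply the first term by $\chi(t-T+1)$. Continue the second as
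$\eps f^{-\theta}$, which is constant on the cap. This defines $\phi$. For
$t\ge T$, the quotient $\phi/(\eps f^{-\theta})$ tends smoothly to $1$.

Any limit of the boundary metrics in this region is the product of $\esf^m$ and
a $k$-dimensional space of curvature $-\hat c^2$. Here
$\hat c=c/\lambda(c)\le1$, by Lemma~\ref{le:curv}. In the limit,
$|\nabla\log f|=\hat c$ and $\Delta\log f=(k-1)\hat c^2$. So
$\mathcal L\phi/\phi$ tends to
\begin{multline*}
m(m-1)-\hat c^2\big[\alpha\theta(\theta-k+1)+k(k-1)\big]\\
=(1-\hat c^2)\,m(m-1)+\hat c^2\,\alpha\big(\tfrac m2-\tfrac34\big).
\end{multline*}
This is bounded below by a positive constant, so $\mathcal L\phi>0$ for large
$i$.
\end{proof}

\section{Einstein metrics on the ball with the same conformal infinity}

It is enough to prove Theorems~\ref{A} and~\ref{C} for a single $\gamma$,
provided that the $N$ metrics are distinguished by $K$ or by $v$. Indeed, let
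$g$ be one of them, and let $\gamma_j\to\gamma$ smoothly. In a collar
\eqref{eq:collar}, consider $g+\chi(z/z_0)z^{-2}(\gamma_j-\gamma)$, with $z_0$
small and fixed, and use the weight $x^\delta$. These metrics satisfy (a) of
Theorem~\ref{th:pert}. They also satisfy (b), because $E=O_\infty(z^2)$
uniformly and $E\to0$ on compact sets. The resulting Einstein metrics converge
to $g$ uniformly in $C^2$, so $K$ and $v$ converge as well.

\subsection{The four-ball}
Here $n=3$, and the tubes have $m=1$ and $k=2$. Let $\theta_1,\theta_2$ be
angles of period $2\pi$, and put $\lambda_0=\lambda(0)$.

\begin{proposition}\label{pr:four}
There is a $v_*>0$ with the following property. For every $\eps>0$ there are
nondegenerate Poincar\'e--Einstein metrics $g^+$ and $g^-$ on $\B^4$, with the
same conformal infinity, such that $v(g^+)\ge v_*$ and $v(g^-)<\eps$.
\end{proposition}

\begin{proof}
For a large integer $i$, let $c(t)=\chi(t/i)$. Define $f$ by $f(0)=1$ and
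$f'/f=c(t)\tanh t$. Thus $f=\cosh t$ for $t\le i$, and $f$ is a constant $f_i$
for $t\ge2i$. For $\ell>0$, let $\mathcal A_\ell$ be the annulus
$(-\infty,3i]\times\esf^1$ with the metric $dt^2+\ell^2f^2d\theta_2^2$. Consider
the tube over $(\mathcal A_\ell,c)$, with fiber angle $\theta_1$. For $t\le i$
its metric is
\[
dr^2+\sinh^2r\,d\theta_1^2+\cosh^2r\,(dt^2+\ell^2\cosh^2t\,d\theta_2^2).
\]
This is part of the quotient of $\h^4$ by a translation of length $2\pi\ell$
along a geodesic. We compactify it as in that quotient, which adds a circle at
$t=-\infty$. By \eqref{eq:inf}, the conformal infinity is a solid torus with the
class of
\begin{equation}\label{eq:two}
d\theta_2^2+\ell^{-2}\omega,\qquad
\omega=f^{-2}\big(dt^2+\lambda(c)^{-2}d\theta_1^2\big).
\end{equation}
For $t\le i$, $\omega$ is the round metric in Mercator coordinates. So $\omega$
is a smooth metric on a disk $D$, cylindrical near $\partial D$ and independent
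of $\ell$.

The key observation is that \eqref{eq:two} can be read in a second way. It is
also the conformal infinity of the tube with $c=0$ and fiber angle $\theta_2$
over $(D,\lambda_0^{-2}\ell^{-2}\omega)$. When $\ell$ is small, this disk is
almost flat. So the solid torus has two approximate fillings, one for each
circle.

Choose $\ell_1,\ell_2<(\lambda_0f_i)^{-1}$. Let $V_1$ be the solid torus
\eqref{eq:two} with $\ell=\ell_1$. Let $V_2$ be the one with $\ell=\ell_2$ and
with the two angles interchanged. Join them by $T^2\times[0,L]$, with the class
of
\[
d\theta_1^2+du^2+F(u/L)^2d\theta_2^2 .
\]
Here $F$ is nondecreasing, equal to $\lambda_0f_i\ell_1$ near $0$, and equal to
$(\lambda_0f_i\ell_2)^{-1}$ near $1$. These values make the pieces match, and we
obtain a smooth conformal class $[\gamma]$ on $\esf^3$.

Now form two surfaces, each from an annulus, a cylinder and a disk:
\begin{align*}
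B^+&=\mathcal A_{\ell_1}\ \cup\ \lambda_0^{-2}(du^2+F^2d\theta_2^2)\ \cup\
(D,\lambda_0^{-2}\ell_2^{-2}\omega),\\
B^-&=\mathcal A_{\ell_2}\ \cup\ \lambda_0^{-2}F^{-2}(du^2+d\theta_1^2)\ \cup\
(D,\lambda_0^{-2}\ell_1^{-2}\omega).
\end{align*}
The angle on $B^+$ is $\theta_2$, and the angle on $B^-$ is $\theta_1$. Extend
$c$ by $0$. Let $X^\pm$ be the compactified tube over $(B^\pm,c)$, whose fiber
angle is the remaining one.

Both $X^+$ and $X^-$ have conformal infinity $[\gamma]$. Each is
$\esf^1\times D^3$ with a $2$-handle attached along $\esf^1\times\{\rm pt\}$,
and so is a $4$-ball. Every diffeomorphism of $\esf^3$ extends to the ball
\cite{Ce}. Hence we may identify both with $\B^4$ in a way that respects the
identification of their boundaries.

Call $(\ell_1,\ell_2,L)$ {\em allowed for $i$} if, on the cylinders and disks of
both $B^+$ and $B^-$, the curvature and its first $i$ derivatives are less than
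$1/i$. This holds when $\ell_1$ and $\ell_2$ are small in terms of $i$, and $L$
is then large. With any allowed choices, the sequences $(B^\pm,c)$ are slowly
varying.

As weight we take $(\cosh r\cosh t)^{-\delta}$ for $t\le0$. We interpolate to
$\cosh^{-\delta}r$ on $0\le t\le1$, and use $\cosh^{-\delta}r$ on the rest. This
is the $\delta$-th power of a defining function, since $\cosh r\cosh t$ is the
hyperbolic cosine of the distance to the closed geodesic $\{r=t=0\}$.

We check (a) and (b) of Theorem~\ref{th:pert}. For $t\le i$ we have $E=0$.
Suppose $p_i$ lies over the annulus, with $t(p_i)$ bounded above. Passing to the
universal cover, we get $\h^4$ in the limit. The limit weight is $z^\delta$, or
else it is at most $C\cosh^{-\delta}r$. These cases are covered by
Lemma~\ref{le:hyp} and by Theorem~\ref{th:tube} with $c=1$. Everywhere else
Lemma~\ref{le:slow} applies.

It follows that we can fix one $i$ such that, for {\em all} allowed parameters,
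both approximate metrics are $2$-bilipschitz to nondegenerate
Poincar\'e--Einstein metrics $g^\pm$ with conformal infinity $[\gamma]$.
Otherwise a sequence of exceptions would contradict Theorem~\ref{th:pert}.

Fix $\ell_1$ too, and let $\ell_2\to0$, choosing $L$ accordingly. The
injectivity radius of $B^+$ stays bounded below. Indeed, its annulus is fixed,
its cylinder is almost flat with circles no shorter than the first one, and its
disk is a fixed disk scaled up. Since $b\ge1$ and the fibers are uniformly
noncollapsed, $v(g^+)\ge v_*>0$. On the other hand, $X^-$ contains a hyperbolic
region around a closed geodesic of length $2\pi\ell_2$. So
$v(g^-)\le C\ell_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} for $n=3$]
By Proposition~\ref{pr:four}, there are pairs $g_j^\pm$, $1\le j\le N$, with
$v(g_j^+)\ge v_*>v(g_1^-)>\dots>v(g_N^-)$. On the disjoint union of $N$ balls,
let $g^{(j)}$ be $g_j^-$ on the $j$-th ball and $g_{j'}^+$ on each other ball
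$j'$. These $N$ metrics have the same conformal infinity, and the numbers
$v(g^{(j)})=v(g_j^-)$ are distinct. Join the balls by $N-1$ handles of index
$1$, applying Theorem~\ref{th:bridge} each time. The result is a ball, and by
assertion (2) the values of $v$ remain distinct.
\end{proof}

\subsection{Higher dimensions}
Let $m=2$ if $n=4$, and $m=3$ if $n\ge5$. Let $k=2$ and $l=n-m-2$. For
$\kappa>0$, Proposition~\ref{pr:ode} gives a Poincar\'e--Einstein metric
\[
g^\kappa=dr^2+a_1^2g_{\esf^m}+\kappa^{-1}a_2^2g_{\esf^2}
+(A_1/A_3)^2a_3^2g_{T^l}
\]
on $X=D^{m+1}\times\esf^2\times T^l$, where $g_{T^l}$ is a fixed flat metric.
Put
\[
\varphi=\tfrac12\log(y_1/y_2),\qquad\Psi(\kappa)=\lim_{r\to\infty}\varphi .
\]
The conformal infinity of $g^\kappa$ is the class of
\begin{equation}\label{eq:prod}
g_{\esf^m}+(m-1)^{-1}e^{2\Psi(\kappa)}g_{\esf^2}+g_{T^l},
\end{equation}
which has positive scalar curvature. The function $\Psi$ is analytic. It is not
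constant, because $\Psi\to\infty$ as $\kappa\to0$.

The next lemma rests on the oscillation discovered by B\"ohm \cite{Bo1}; see
also \cite{AUW} for $l=0$.

\begin{lemma}\label{le:osc}
The function $\Psi$ has arbitrarily large zeros.
\end{lemma}

\begin{proof}
By \eqref{eq:ode},
\begin{equation}\label{eq:phi}
\varphi''+\Theta\varphi'=y_2-y_1=-y_2(e^{2\varphi}-1),
\end{equation}
and $\varphi\to\infty$ as $r\to0$. So the zeros of $\varphi$ are simple. Their
number is finite and locally constant on the set $\{\kappa:\Psi(\kappa)\ne0\}$.
It therefore suffices to show that this number tends to infinity with $\kappa$.

Rescaling $r$ and $a_1$ by $\sqrt\kappa$ leaves $\varphi$ unchanged, and turns
$(\kappa,\Lambda)$ into $(1,n/\kappa)$. So it is enough to show that $\varphi$
changes sign infinitely often when $(\kappa,\Lambda)=(1,0)$. That solution has
$a_3\equiv1$. It is global, with $p_1,p_2>0$, by the argument in
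Proposition~\ref{pr:ode}.

Let $d=m+k\in\{4,5\}$, and set
\[
\Omega=(y_1^my_2^k)^{1/(2d)},\qquad H=\frac\Theta{d\,\Omega}>0,\qquad
d\tau=\Omega\,dr .
\]
Let a dot denote $d/d\tau$. From \eqref{eq:ode} we get
$\Theta^2=\sum d_j(p_j^2+y_j)$. This and \eqref{eq:phi} become
\begin{gather*}
d(d-1)H^2=\tfrac{mk}d\,\dot\varphi^2+U(\varphi),\qquad
U(\varphi)=me^{2k\varphi/d}+ke^{-2m\varphi/d},\\
\ddot\varphi+(d-1)H\dot\varphi=-\tfrac d{2mk}\,U'(\varphi).
\end{gather*}
This is damped motion in a proper, strictly convex potential with minimum at
$0$. In particular $H$ is nonincreasing. Since $(1/\Omega)'=H$, we have
$\tau\to\infty$ as $r\to\infty$. Hence $(\varphi,\dot\varphi)\to(0,0)$. The
linearization there is
\[
\ddot\varphi+\sqrt{d-1}\,\dot\varphi+2\varphi=0 .
\]
As $d<9$, the origin is a focus. So $\varphi$ changes sign infinitely often.
\end{proof}

\begin{lemma}\label{le:generic}
The metric $g^\kappa$ is nondegenerate for all $\kappa$ outside a discrete
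subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:ode}, the operators
$P:x^\delta C^{2,1/2}\to x^\delta C^{0,1/2}$ of the metrics $g^\kappa$ act
between fixed Banach spaces and depend analytically on $\kappa$. They are
Fredholm of index zero. By the analytic Fredholm theorem, it suffices to find
one $\kappa$ for which $P$ is injective.

Let $\kappa\to0$, and use the weight $\cosh^{-\delta}r$. At $\kappa=0$ we have
$a_2=a_3$. So every limit is either the tube with $c=0$ and base $\R^{n-m}$, or
$(\h^{n+1},z^\delta)$. Thus (a) of Theorem~\ref{th:pert} holds, and
Claim~\ref{cl:est} gives injectivity for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} for $n\ge4$, and of Theorem~\ref{C}]
The function $K(g^\kappa)$ is continuous in $\kappa$. It tends to infinity with
$\kappa$, because $\esf^2$ has curvature $\kappa$ and is totally geodesic at
$r=0$. By Lemma~\ref{le:osc}, we can choose $2N$ zeros of $\Psi$, and intervals
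$I_j$ around them, on which $K(g^\kappa)$ takes values in pairwise disjoint
subsets of $(K_0,\infty)$.

Since $\Psi$ is analytic and not constant, each $\Psi(I_j)$ contains a one-sided
neighborhood of $0$. For at least $N$ of the intervals it is the same side.
Choose a value in these $N$ images that is not $\Psi(\kappa)$ for any degenerate
$g^\kappa$. This is possible by Lemma~\ref{le:generic}. We obtain $N$
nondegenerate Poincar\'e--Einstein metrics on $X$ with the same conformal
infinity \eqref{eq:prod}, and with distinct values of $K$, all greater than
$K_0$.

It remains to turn $X$ into a ball. Let $e\ge1$ and $j\ge0$. A handle
decomposition of $T^j$ shows that $D^{e+1}\times T^j$ arises from
$[0,1]\times\esf^e\times T^j$ by attaching handles of indices between $e+1$ and
$e+1+j$. Multiplying by a disk, we see that handles of those indices turn a
product of $\esf^e\times T^j$ with a disk of positive dimension into a product
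of $T^j$ with a disk. Apply this first with $(e,j)=(2,l)$, and then with $e=1$
and $j=l-1,\dots,0$. Thus $X$ becomes the closed ball after finitely many
handles of indices between $2$ and $l+3$ are attached. Note that $l+3=n-1$ if
$n=4$, and $l+3=n-2$ if $n\ge5$.

Attach these handles one at a time. At each step apply Theorem~\ref{th:bridge}
to all $N$ metrics, with the same large $i$. They keep a common conformal
infinity, and they remain nondegenerate. By assertion (1), their values of $K$
remain distinct and greater than $K_0$. If $n\ge5$, assertion (3) lets us choose
a boundary metric of positive scalar curvature at every step.
\end{proof}

\end{document}
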